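\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\n}{{\vec n}}
\newcommand{\p}{{\vec p}}
\newcommand{\vv}{{\vec v}}
\newcommand{\e}{{\vec e}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\KS}{\mathcal{KS}}

\begin{document}

\title{A Killip--Simon theorem for Nikishin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
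We prove that the banded Hessenberg matrix of a Nikishin system is a Hilbert--Schmidt perturbation of the periodic matrix attached to a system of intervals if and only if every generating measure satisfies the Killip--Simon conditions on its interval. The same criterion holds for the recurrence coefficients of multi-level Hermite--Pad\'e polynomials and of Cauchy biorthogonal polynomials. We deduce necessary and sufficient conditions for the strong asymptotics of these polynomials. In particular, for measures supported on the intervals, Szeg\H{o}'s condition is necessary. The main tool is a Killip--Simon theorem for varying measures.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The sharpest results of Szeg\H{o}'s theory are equivalences between a property of a measure and a property of its recurrence coefficients. On the real line the central result of this kind is due to R. Killip and B. Simon, and we begin by recalling it.

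For a compact interval $I$, let $\mathcal M(I)$ be the set of finite positive Borel measures whose support is an infinite subset of $I$. The monic orthogonal polynomials $P_k$ of $\mu\in\mathcal M(I)$ satisfy
\[
 zP_k=P_{k+1}+b_kP_k+a_k^2P_{k-1},\qquad a_k=\sqrt{\gamma_k/\gamma_{k-1}},\qquad \gamma_k:=\int P_k^2\,d\mu ,
\]
with $a_0:=0$. Let $\mu'$ be the density of the absolutely continuous part of $\mu$, and let $\Delta$ be a non-degenerate compact interval. We write $\mu\in\KS(\Delta)$ if
\[
 \int_\Delta \ln\mu'(x)\,\dist(x,\RR\setminus\Delta)^{1/2}\,dx>-\infty
 \qquad\text{and}\qquad
 \sum_{x\in\supp\mu\setminus\Delta}\dist(x,\Delta)^{3/2}<\infty .
\]
The second condition includes the requirement that $\supp\mu\setminus\Delta$ be at most countable. Szeg\H{o}'s condition is the first one with the exponent $1/2$ replaced by $-1/2$. Put $d\nu=(2\pi)^{-1}\sqrt{4-x^2}\,dx$ on $[-2,2]$ and
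\[
 \K(\mu):=\int\ln\frac{\nu'}{\mu'}\,d\nu+\sum_{x\in\supp\mu\setminus[-2,2]}\int_2^{|x|}\sqrt{t^2-4}\,dt\in(-\infty,+\infty].
\]
Thus $\K(\mu)<\infty$ means that $\mu\in\KS([-2,2])$.

\begin{theorem}[R. Killip and B. Simon \cite{KS}; see also {\cite[Chap.~3]{Simon}}]\label{thKS}
For every $\mu\in\mathcal M(I)$,
\begin{equation}\label{sumrule}
 \K(\mu)=-\ln\gamma_0+\frac12\sum_{k\ge0}b_k^2+\sum_{k\ge1}(a_k^2-1-\ln a_k^2),
\end{equation}
where both sides may be $+\infty$. In particular, $\sum_k\big((a_k-1)^2+b_k^2\big)<\infty$ if and only if $\mu\in\KS([-2,2])$.
\end{theorem}

Using this theorem, D. Damanik and B. Simon \cite{DS} showed that the orthonormal polynomials have strong asymptotics exactly when $\mu\in\KS([-2,2])$ and the series $\sum(a_k-1)$ and $\sum b_k$ converge. Theorem \ref{thKS} has been extended to periodic and finite gap Jacobi matrices \cite{DKS,Yud}. All these results concern self-adjoint operators.

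For multiple orthogonal polynomials the Jacobi matrix is replaced by a non-symmetric banded Hessenberg matrix. A perturbation theory for such matrices was proposed as an open direction in \cite[\S4.2]{VAC}. For Nikishin systems the known theorems go from the measures to the polynomials. If the generating measures have almost everywhere positive densities, then ratio asymptotics hold \cite{ALR,GLM} and the recurrence coefficients have periodic limits \cite{AKLR}; the limit matrix is studied in \cite{DLL}. Szeg\H{o}'s condition implies strong asymptotics. This was proved by A.I. Aptekarev \cite{Apt} for diagonal multi-indices and absolutely continuous measures, and by L.G. Gonz\'alez Ricardo and G. L\'opez Lagomasino \cite{GL} for multi-level polynomials and general Szeg\H{o} measures. Sufficient conditions for Angelesco systems and for varying weights are given in \cite{ADY,DY}. Starting instead from the coefficients, summable perturbations of a constant two-diagonal Hessenberg matrix are analyzed in \cite{AKS}.

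We know of no equivalence of the type of Theorem \ref{thKS} for multiple orthogonality. The purpose of this paper is to prove the theorems of Killip--Simon and Damanik--Simon for Nikishin systems with any number of measures, and to obtain from them the converse of the main theorem of \cite{GL}.

\subsection{Nikishin systems and their recurrence relations}
Fix $m\ge2$, compact intervals $I_1,\dots,I_m$ with $I_j\cap I_{j+1}=\varnothing$, and measures $\sigma_j\in\mathcal M(I_j)$. Intervals with index $0$ or $m+1$ are understood to be empty. Write $\widehat\sigma(z)=\int(z-x)^{-1}d\sigma(x)$ and $d\langle\sigma,\tau\rangle=\widehat\tau\,d\sigma$. The Nikishin system $\mathcal N(\sigma_1,\dots,\sigma_m)$ \cite{Nik} consists of the $m$ measures $\sigma_1$, $\langle\sigma_1,\sigma_2\rangle$, $\langle\sigma_1,\langle\sigma_2,\sigma_3\rangle\rangle,\dots$

For $\n\in\ZZ_+^m$ let $\eta_{\n,j}=n_1+\dots+n_j$ and $|\n|=\eta_{\n,m}$. The unit vectors are $\e_1,\dots,\e_m$, and $\vec1=(1,\dots,1)$.

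\begin{definition}
The forms of a polynomial $Q$ are $\A_m=Q$ and $\A_{j-1}(z)=\int\frac{\A_j(x)}{z-x}\,d\sigma_j(x)$, $j=m,\dots,1$. The multi-level Hermite--Pad\'e polynomial $Q_\n$ is the monic polynomial of degree $|\n|$ whose forms $\A_j=\A_{\n,j}$ satisfy
\begin{equation}\label{ML}
 \A_{j-1}(z)=O(z^{-n_j-1}),\qquad z\to\infty,\qquad j=1,\dots,m .
\end{equation}
\end{definition}

Up to a common sign, these are the forms of \cite{GL}; the construction is due to V.G. Lysov \cite{Lys}. The following facts are proved in \cite[Lemma 2.2]{GLM} and \cite[\S2.1]{GL}. No non-zero polynomial of degree less than $|\n|$ satisfies \eqref{ML}, so $Q_\n$ exists and is unique. For $Q_\n$ the orders in \eqref{ML} are exact. The form $\A_{\n,j}$ has exactly $\eta_{\n,j}$ zeros in $\CC\setminus I_{j+1}$; they are simple and lie in $I_j$. Let $Q_{\n,j}$ be the monic polynomial with these zeros, and $Q_{\n,0}=Q_{\n,m+1}=1$. Starting from $h_{\n,m}=1$, define for $j=m,\dots,1$
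\begin{equation}\label{varying}
 d\mu_{\n,j}=\frac{|h_{\n,j}|\,d\sigma_j}{|Q_{\n,j-1}Q_{\n,j+1}|},\qquad
 \kappa_{\n,j}^{-2}=\int Q_{\n,j}^2\,d\mu_{\n,j},\qquad
 h_{\n,j-1}(z)=\kappa_{\n,j}^2\int\frac{Q_{\n,j}^2(x)}{z-x}\,d\mu_{\n,j}(x).
\end{equation}
Then $Q_{\n,j}$ is the monic orthogonal polynomial of degree $\eta_{\n,j}$ of $\mu_{\n,j}$.

When all components of $\n$ are positive, we have the nearest neighbor relations \cite{AL}
\begin{equation}\label{NN}
 zQ_\n=Q_{\n+\e_l}+\mathsf b_{\n,l}Q_\n+\sum_{i=1}^m\mathsf a_{\n,i}Q_{\n-\e_i},\qquad l=1,\dots,m .
\end{equation}
Let $\vec s(k)$ be the multi-index with $|\vec s(k)|=k$ and $s_1\le\dots\le s_m\le s_1+1$. The polynomials $Q_{\vec s(k)}$ form the usual step-line sequence of type II multiple orthogonal polynomials of $\mathcal N(\sigma_m,\dots,\sigma_1)$ \cite[Proposition 1.1]{Lys}. They satisfy
\begin{equation}\label{step}
 zQ_{\vec s(k)}=Q_{\vec s(k+1)}+\sum_{i=0}^{\min(k,m)}c_{k,i}\,Q_{\vec s(k-i)} .
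\end{equation}
The Hessenberg matrix $H$ of the system has entries $H_{k,k+1}=1$ and $H_{k,k-i}=c_{k,i}$, all others being zero.

\subsection{Statement of the main results}
Let $\vec\Delta=(\Delta_1,\dots,\Delta_m)$ be non-degenerate compact intervals with $\Delta_j\cap\Delta_{j+1}=\varnothing$. For the moment no relation between $\Delta_j$ and $I_j$ is assumed. Take the sheets $\overline\CC\setminus(\Delta_j\cup\Delta_{j+1})$, $j=0,\dots,m$, and glue sheets $j-1$ and $j$ crosswise along $\Delta_j$. The result is a compact Riemann surface $\mathcal R$ of genus zero. The restriction of a function on $\mathcal R$ to sheet $j$ carries the subscript $j$. Let $\chi:\mathcal R\to\overline\CC$ be the conformal bijection with $\chi_m(z)=z+O(1/z)$ at infinity. Comparing poles gives
\begin{equation}\label{unif}
 z=\chi+\sum_{l=1}^m\frac{\mathsf a_l}{\chi-\mathsf b_l},\qquad \mathsf b_l=\chi_{l-1}(\infty),
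\end{equation}
with real $\mathsf a_l\ne0$ and distinct real $\mathsf b_l$. Put
\[
 \psi^{\n}:=\prod_{l=1}^m(\chi-\mathsf b_l)^{n_l}.
\]
By \eqref{unif}, these functions satisfy \eqref{NN} with the constant coefficients $\mathsf a_i,\mathsf b_l$. For $k\ge m$ they also satisfy \eqref{step}, with unique coefficients $c^*_{k,i}$. Indeed, after division by $\psi^{\vec s(k-m)}$ this amounts to expanding $z\psi^{\vec1}$, a monic polynomial in $\chi$ of degree $m+1$, in a basis of monic polynomials. The $c^*_{k,i}$ have period $m$ in $k$. They define a periodic Hessenberg matrix $H_{\vec\Delta}$, which is the limit matrix of \cite{AKLR}.

As in \cite{GL}, we consider rays whose direction $\p\in\ZZ_+^m$ satisfies
\begin{equation}\label{ray}
 p_1\ge p_2\ge\dots\ge p_m\ge0,\qquad p_1>0 .
\end{equation}

\begin{theorem}\label{main}
Let $\p$ satisfy \eqref{ray}. The following are equivalent.
\begin{itemize}
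\item[(a)] $\sigma_j\in\KS(\Delta_j)$ for $j=1,\dots,m$.
\item[(b)] $H-H_{\vec\Delta}$ is a Hilbert--Schmidt operator, that is, $\sum_{k,i}(c_{k,i}-c^*_{k,i})^2<\infty$.
\item[(c)] For every $\vv\in\ZZ_+^m$ with positive components,
\[
 \sum_{n\ge0}\sum_{l=1}^m\Big((\mathsf a_{n\p+\vv,l}-\mathsf a_l)^2+(\mathsf b_{n\p+\vv,l}-\mathsf b_l)^2\Big)<\infty .
\]
\end{itemize}
\end{theorem}

In view of Theorem \ref{thKS}, condition (b) holds exactly when the Jacobi matrix of each $\sigma_j$ is a Hilbert--Schmidt perturbation of the constant Jacobi matrix with spectrum $\Delta_j$. No regularity of the measures is assumed in advance, and their singular parts on $\Delta_j$ are arbitrary. The measures $\sigma_1,\dots,\sigma_{m-1}$ enter the orthogonality relations of $Q_{\vec s(k)}$ only through functions that are analytic near $I_m$. Nevertheless, (b) determines their essential supports and forces their densities to be positive almost everywhere there.

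We turn to strong asymptotics. Write $\eta_j=\eta_{\p,j}$, $\eta_0=\eta_{m+1}=0$, and $U^\lambda(z)=-\int\ln|z-x|\,d\lambda(x)$. By \cite[Lemma 2.4]{GL}, under \eqref{ray} there are probability measures $\lambda_j$ with support $\Delta_j$ and constants $\omega_j$ such that
\begin{equation}\label{equil}
 2\eta_jU^{\lambda_j}-\eta_{j-1}U^{\lambda_{j-1}}-\eta_{j+1}U^{\lambda_{j+1}}=2\eta_j\omega_j\quad\text{on }\Delta_j,\qquad j=1,\dots,m .
\end{equation}
Let $\Phi_j(z)=\exp\int\ln(z-x)\,d\lambda_j(x)$ and $C_j=e^{\omega_j}$. When $\Delta_j\subset I_j$ for all $j$, we say that \emph{strong asymptotics hold along $\p$} if, for $j=1,\dots,m$, the limits
\begin{equation}\label{SA}
 \lim_{n\to\infty}\frac{Q_{n\p,j}(z)}{\Phi_j^{n\eta_j}(z)},\qquad
 \lim_{n\to\infty}\frac{\kappa_{n\p,j}}{C_j^{n\eta_j}}\in(0,\infty)
\end{equation}
exist, the first one locally uniformly in $\overline\CC\setminus I_j$.

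Iterating the recurrence relations produces a matrix polynomial $M_n(z)$ of order $m+1$ that advances their solutions from $n\p$ to $(n+1)\p$. The limit coefficients produce a matrix polynomial $M(z)$. These transfer matrices are defined in Subsection \ref{sslimit}. For $\p=\vec1$ one may take the product of $m$ consecutive companion matrices of \eqref{step}.

\begin{theorem}\label{thSA}
Let $\p$ satisfy \eqref{ray} and let $\Delta_j\subset I_j$, $j=1,\dots,m$. Strong asymptotics hold along $\p$ if and only if the equivalent conditions of Theorem \ref{main} hold and the series of polynomials in $(y,z)$
\begin{equation}\label{series}
 \sum_n\big[\det(y-M_n(z))-\det(y-M(z))\big]
\end{equation}
converges coefficientwise.
\end{theorem}

For a single measure one has $\det(y-M_n(z))=y^2-(z-b_n)y+a_n^2$, so this is the exact analogue of the criterion in \cite{DS}.

\begin{corollary}\label{corSz}
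Suppose that $I_j=\Delta_j$, $j=1,\dots,m$, and let $\p$ satisfy \eqref{ray}. The following are equivalent.
\begin{itemize}
\item[(a)] Every $\sigma_j$ satisfies Szeg\H{o}'s condition on $\Delta_j$.
\item[(b)] Strong asymptotics hold along $\p$.
\item[(c)] $H-H_{\vec\Delta}$ is Hilbert--Schmidt and \eqref{series} converges for the transfer matrices of \eqref{step}.
\end{itemize}
\end{corollary}

The implication (a)$\Rightarrow$(b) of the corollary is \cite[Theorem 1.4]{GL}. This is the only place where that theorem is used.

The proofs rest on a scalar theorem for varying measures. Let $I\supset[-2,2]$ be a compact interval. Let $\U$ be a bounded convex open neighborhood of $I$ in $\CC$, symmetric about $\RR$, and let $\Gamma\subset\U\setminus I$ be a smooth Jordan curve surrounding $I$. Write $z=\zeta+1/\zeta$ with $|\zeta|<1$. For $\mu\in\mathcal M(I)$ set
\[
 R_k(z)=\int\frac{P_k(x)}{z-x}\,d\mu(x),\qquad
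 \delta_k(\mu):=\Big\|\frac{P_{k+1}}{P_k}-\frac1\zeta\Big\|_\Gamma+\Big\|\frac{R_{k+1}}{R_k}-\zeta\Big\|_\Gamma ,
\]
with uniform norms. A sequence of pairs $(W_n,N_n)$, with integers $N_n\to\infty$, is called \emph{admissible} if $W_n=\ln w_n+B_n$ in $\U$, where
\begin{itemize}
\item the $w_n$ are polynomials, positive on $I$, with $\deg w_n\le2N_n+o(N_n)$, whose zeros lie in a fixed compact set $Z\subset\RR\setminus\overline\U$;
\item the $B_n$ are holomorphic and uniformly bounded in $\U$, and real on $\U\cap\RR$.
\end{itemize}

\begin{theorem}\label{thvar}
Let $\sigma\in\mathcal M(I)$ and let $(W_n,N_n)$ be admissible, with $N_n=pn+q$ for integers $p\ge1$, $q\ge0$. Assume that the functions $V_n=W_{n+1}-W_n$ are uniformly bounded in $\U$ and converge on $[-2,2]$. Then
\[
 \sigma\in\KS([-2,2])\quad\Longleftrightarrow\quad\sum_n\delta_{N_n}(e^{-W_n}\sigma)^2<\infty .
\]
\end{theorem}

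\subsection{Outline of the paper}
Subsections 2.1--2.3 collect the facts we need about the forms and the limit problem. In Subsection 2.4 we prove a sum rule for varying measures. It says that the part of the sum \eqref{sumrule} for $e^{-W_n}\sigma$ which lies beyond the index $N_n$ tends to zero when $\K(\sigma)<\infty$. Consecutive varying measures are joined by a Toda flow. Under this flow the terms of \eqref{sumrule} obey a local conservation law with a quadratic flux (Subsection 2.5). The bound on $\deg w_n$ forces $N_n$ to advance faster than any small wave of the flow. The loss of the tail therefore controls $\sum\delta_{N_n}^2$, which gives Theorem \ref{thvar} in Subsection 3.1. The weighted estimate used there is modeled on Kato's smoothing estimate and the Martel--Merle monotonicity argument for the KdV equation \cite{Kato,MM}. Subsection 2.6 links the scalar quantities $\delta_k$ with the Nikishin system, in both directions. Theorem \ref{main} is proved in Subsection 3.2, and Subsections 3.3 and 3.4 contain the applications.

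\section{Auxiliary results}

\subsection{Some useful relations}\label{ssrel}
Fix neighborhoods $\U_j$ of $I_j$ and curves $\Gamma_j\subset\U_j$ as above, with $\overline\U_j\cap\overline\U_{j+1}=\varnothing$. From \cite[\S2.1]{GL} we take the formulas
\begin{equation}\label{forms}
 \A_{\n,j}=\pm\frac{h_{\n,j}\,Q_{\n,j}}{Q_{\n,j+1}}\prod_{i>j}\kappa_{\n,i}^{-2},\qquad
 \frac{\A_{\n,j-1}(z)}{Q_{\n,j-1}(z)}=\int\frac{\A_{\n,j}(x)}{z-x}\frac{d\sigma_j(x)}{Q_{\n,j-1}(x)} .
\end{equation}

\begin{lemma}\label{lembound}
The functions $|Q_{\n+\e_l,j}/Q_{\n,j}|$ and $|h_{\n,j-1}|$ are bounded above and away from zero on compact subsets of $\CC\setminus I_j$, uniformly in $\n$.
\end{lemma}

\begin{proof}
The function $h_{\n,j-1}$ is the Cauchy transform of a probability measure on $I_j$, which gives the second claim. For the first it suffices to show that the zeros of the two polynomials interlace. We recall the standard argument, as in \cite{ALR}.

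Let $\A_0,\dots,\A_m$ be the forms of a non-trivial real combination of $Q_\n$ and $Q_{\n+\e_l}$. They satisfy \eqref{ML}. By \cite[Lemma 2.1]{GLM}, if $\A_{i-1}$ has $k$ zeros in $\CC\setminus I_i$, counting multiplicities, then $\A_i$ has at least $k+n_i$ sign changes in $I_i$. Since $\deg\A_m\le|\n|+1$, the form $\A_j$ has at least $\eta_{\n,j}$ sign changes and at most $\eta_{\n,j}+1$ zeros in $I_j$. Hence it has no multiple zero there. Thus the Wronskian of $\A_{\n,j}$ and $\A_{\n+\e_l,j}$ does not vanish on $I_j$, and their zeros interlace.
\end{proof}

We shall need the recurrence relations for all the forms. Let $\mathcal V(\n,d)$ be the space of polynomials of degree at most $d$ that satisfy \eqref{ML}. For $d\ge|\n|$ its dimension is $d-|\n|+1$. If all $n_j\ge1$, then $\int\A_{\n,j}\,d\sigma_j=0$ for every $j$. The forms of $zQ_\n$ are therefore $z\A_{\n,j}$, and $zQ_\n\in\mathcal V(\n-\vec1,|\n|+1)$. This space has dimension $m+2$. The polynomials on the right of \eqref{NN} are a basis of it, because the orders in \eqref{ML} are exact. For $\n=\vec s(k)$ so are those on the right of \eqref{step}. This proves both relations. It also shows that they remain valid with $\A_{\cdot,j}$ in place of $Q_\cdot$ (for $k\ge m$ in \eqref{step}).

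\subsection{The limit problem and the transfer matrices}\label{sslimit}
Let $g_j$ be the Green function of $\overline\CC\setminus\Delta_j$ with pole at $\infty$. Let $\mathcal P_jf$ be the harmonic function in $\overline\CC\setminus\Delta_j$ with boundary values $f|_{\Delta_j}$.

\begin{lemma}\label{lemlin}
Let $E_j\subset\overline\CC\setminus\Delta_j$ be compact sets containing $\Delta_{j-1}\cup\Delta_{j+1}\cup\{\infty\}$. Let $f_j$ be real continuous functions on $E_j$ with $f_j(\infty)=0$, and put $f_0=f_{m+1}=0$. If for some constants $k_j$
\[
 \big|f_j+k_j-\tfrac12\mathcal P_j(f_{j-1}+f_{j+1})\big|\le\delta\quad\text{on }E_j,\qquad j=1,\dots,m,
\]
then $|f_j|+|k_j|\le C\delta$, where $C$ depends only on the sets.
\end{lemma}

\begin{proof}
By Harnack's inequality there is $c<1$ with $\osc_{E_j}\mathcal P_jf\le c\osc_{\Delta_j}f$ for all $f$ and $j$. Hence $x=\max_j\osc_{E_j}f_j$ satisfies $x\le cx+2\delta$. This bounds the $f_j$, and evaluation at $\infty$ bounds the $k_j$.
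\end{proof}

Let $\vv\in\ZZ_+^m$. The product $\psi_j^\vv\cdots\psi_m^\vv$ is holomorphic and zero free in $\CC\setminus\Delta_j$, and it has order $\eta_{\vv,j}$ at infinity. Let $F_j^\vv$ be this product divided by its leading coefficient. Then $F_0^\vv=F_{m+1}^\vv=1$, $F_m^\vv=\psi_m^\vv$, and $\psi_j^\vv$ is a constant multiple of $F_j^\vv/F_{j+1}^\vv$. By symmetry, $|\psi^\vv_j|=|\psi^\vv_{j-1}|$ on $\Delta_j$. Consequently
\begin{equation}\label{Feq}
 \ln|F_j^\vv|+k_j^\vv=\eta_{\vv,j}\,g_j+\tfrac12\mathcal P_j\ln|F_{j-1}^\vv F_{j+1}^\vv|
\end{equation}
for certain constants $k_j^\vv$.

\begin{lemma}\label{lemorder}
Let $\p$ satisfy \eqref{ray} and put $\Lambda_j:=\psi_j^\p$. Then, with $\Phi_0=\Phi_{m+1}=1$,
\begin{equation}\label{Lambda}
 \Lambda_j=\pm\frac{\Phi_j^{\eta_j}}{\Phi_{j+1}^{\eta_{j+1}}}\prod_{i>j}C_i^{-2\eta_i}.
\end{equation}
The functions $|\Lambda_j|$ are continuous and positive in $\CC$, and $|\Lambda_{j-1}|\le|\Lambda_j|$ with equality only on $\Delta_j$.
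\end{lemma}

\begin{proof}
By \eqref{equil} the potentials are continuous, and the functions $\Phi_j^{\eta_j}$ satisfy a system of the form \eqref{Feq} with $\vv=\p$. Lemma \ref{lemlin} with $\delta=0$ gives $F_j^\p=\Phi_j^{\eta_j}$. The real constants in \eqref{Lambda} are then determined by $\Lambda_m=F_m^\p$, by \eqref{equil}, and by $|\Lambda_{j-1}|=|\Lambda_j|$ on $\Delta_j$. It follows that
\[
 \ln|\Lambda_j/\Lambda_{j-1}|=2\eta_j(\omega_j-U^{\lambda_j})+\eta_{j-1}U^{\lambda_{j-1}}+\eta_{j+1}U^{\lambda_{j+1}} .
\]
This function vanishes on $\Delta_j$, and it is superharmonic and non-constant in $\CC\setminus\Delta_j$. It is bounded below, because \eqref{ray} gives $\eta_{j-1}+\eta_{j+1}\le2\eta_j$. By the minimum principle it is positive off $\Delta_j$.
\end{proof}

A \emph{transfer system} along $\p$ consists of multi-indices $\vv_0,\dots,\vv_m$, two of which differ by $\e_1$, and matrix polynomials $M_n$, $M$ of bounded degree. We require that the column vectors $\vec\A_{n,j}=(\A_{n\p+\vv_i,j})_{i=0}^m$ and $\mathbf v_j=(\psi_j^{\vv_i})_{i=0}^m$ satisfy
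\begin{equation}\label{transfer}
 \vec\A_{n+1,j}=M_n\vec\A_{n,j},\qquad M\mathbf v_j=\Lambda_j\mathbf v_j,\qquad j=0,\dots,m .
\end{equation}
The system is \emph{square summable} if the coefficients of $M_n-M$ are square summable in $n$. Theorem \ref{thSA} refers to either of the following two systems.

For \eqref{step}, take $\p=\vec1$ and $\vv_i=\vec s(i)$, and apply \eqref{step} $m$ times.

For \eqref{NN}, take $\vv_0=2\cdot\vec1$ and $\vv_i=\vv_0-\e_i$. Subtracting two of the relations \eqref{NN} at $\n-\e_i$ gives
\[
 Q_{\n+\e_l-\e_i}=Q_\n+(\mathsf b_{\n-\e_i,i}-\mathsf b_{\n-\e_i,l})Q_{\n-\e_i}.
\]
Together with \eqref{NN}, this carries $(Q_\n,Q_{\n-\e_1},\dots,Q_{\n-\e_m})$ to the corresponding vector at $\n+\e_l$. Let $M_n$ be the product of $|\p|$ such steps, taken in a fixed order.

In both cases the entries of $M_n$ are fixed polynomials in $z$ and in finitely many recurrence coefficients near $n\p$. The matrix $M$ is obtained by inserting the limit coefficients. Hence each of the conditions (b) and (c) of Theorem \ref{main} yields a square summable transfer system.

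\subsection{Approximation with prescribed poles}
The next lemma is a variant of the classical interpolation construction of Walsh.

\begin{lemma}\label{lemapprox}
Let $I'$ be a compact interval and let $d_n\to\infty$ be integers. Let $w_n$ be real polynomials with $\deg w_n\le d_n+o(d_n)$, whose zeros lie in a compact set $Z\subset\RR\setminus I'$. If $f$ is holomorphic near $I'$, there are polynomials $T_n$ with $\deg T_n<d_n$ and
$\limsup_n\|f-T_n/w_n\|_{I'}^{1/d_n}<1$.
\end{lemma}

\begin{proof}
Factor $w_n=w\tilde w$ with $\deg w\le d_n$ and $\tilde w$ monic of degree $o(d_n)$. Let $\phi$ map $\overline\CC\setminus I'$ conformally onto the unit disk, with $\phi(\infty)=0$ and $\phi$ real on $\RR\setminus I'$. Put
\[
 \beta=\phi^{\,d_n-\deg w}\prod_{w(y)=0}\frac{\phi-\phi(y)}{1-\phi(y)\phi},\qquad S=\beta+\frac1\beta .
\]
The function $S$ is invariant under $\phi\mapsto1/\phi$, so it is rational, and $wS$ is a polynomial of degree at most $d_n$. We have $|S|\le2$ on $I'$. On a fixed contour $\Gamma'$ close to $I'$ we have $|S|\ge e^{cd_n}$ for large $n$, with $c>0$. Now
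\[
 T_n(x)=\frac{w(x)}{2\pi i}\oint_{\Gamma'}\frac{f(z)\tilde w(z)}{z-x}\Big(1-\frac{S(x)}{S(z)}\Big)dz
\]
is a polynomial of degree less than $d_n$. By Cauchy's formula, on $I'$,
\[
 |f-T_n/w_n|\le Ce^{-cd_n}\max_{\Gamma'}|\tilde w|\big/\min_{I'}|\tilde w|=e^{-cd_n+o(d_n)} .\qedhere
\]
\end{proof}

\begin{lemma}\label{lemdecay}
Let $\p$ satisfy \eqref{ray} and let $\n=n\p+\vv$ with $\vv$ fixed. For $z\notin\RR$ and $j=1,\dots,m$,
\[
 \limsup_{n\to\infty}|\A_{\n,j-1}(z)/\A_{\n,j}(z)|^{1/n}<1 .
\]
\end{lemma}

\begin{proof}
Let $\mu=\mu_{\n,j}$ and $N=\eta_{\n,j}\ge n$. By \eqref{ray}, $\deg(Q_{\n,j-1}Q_{\n,j+1})\le2N+O(1)$. Removing a bounded number of linear factors from this product and adjusting the sign, we get a polynomial $w$ that is positive on $I_j$ and has degree less than $2N$. By \eqref{forms} and Lemma \ref{lembound}, the quotient in question is $O(|w(z)R_N(z)/P_N(z)|)$.

Let $\mu^*$ be the Gauss quadrature measure of $\mu$ with $N$ nodes. It has the same moments as $\mu$ up to order $2N-1$, and $R_N/P_N=\widehat\mu-\widehat{\mu^*}$. Therefore
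\[
 w(z)\frac{R_N(z)}{P_N(z)}=\int\Big(\frac1{z-x}-\frac{T(x)}{w(x)}\Big)w(x)\,d(\mu-\mu^*)(x),\qquad\deg T<2N .
\]
The positive measures $w\mu$ and $w\mu^*$ have the same mass, which is bounded in $n$. It remains to apply Lemma \ref{lemapprox}.
\end{proof}

\subsection{A sum rule for varying measures}
In this subsection and the next we work in the scalar setting of Theorem \ref{thvar}. For $\mu\in\mathcal M(I)$, merge the recurrence coefficients into a single sequence
\[
 u_{2k}=b_k,\qquad u_{2k-1}=a_k^2-1,\qquad k\ge0 .
\]
These numbers are bounded by a constant depending only on $I$. Put
\[
 \varepsilon_0=\tfrac12b_0^2-\ln\gamma_0,\qquad \varepsilon_{2k}=\tfrac12b_k^2,\qquad\varepsilon_{2k-1}=a_k^2-1-\ln a_k^2,\qquad k\ge1 .
\]
Then $\K(\mu)=\sum_{r\ge0}\varepsilon_r$, and $\varepsilon_r\ge0$ for $r\ge1$. Fix $\rho\in(0,1)$ with $\max_\Gamma|\zeta|<\rho^2$ and set
\[
 D_L(\mu)=\sum_{r\ge-1}\rho^{|r-L|}|u_r| .
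\]
If $W$ is real and continuous on $I$, the definition of $\K$ gives
\begin{equation}\label{shift}
 \K(e^{-W}\mu)=\K(\mu)+\int W\,d\nu .
\end{equation}
By \eqref{sumrule} and Fatou's lemma, $\K$ is lower semicontinuous under weak convergence in $\mathcal M(I')$, for any compact interval $I'$. As in \cite{KS}, we combine this with a truncation.

\begin{lemma}\label{lemsum}
Let $\sigma\in\mathcal M(I)$, let $(W_n,N_n)$ be admissible, and put $\mu_n=e^{-W_n}\sigma$. Then
\begin{equation}\label{varsum}
 \mathcal E_n:=\sum_{r=0}^{2N_n}\varepsilon_r(\mu_n)-\int W_n\,d\nu\longrightarrow\K(\sigma),
\end{equation}
whether $\K(\sigma)$ is finite or not. If it is finite, then
\begin{equation}\label{tail}
 \sup\{D_L(\mu_n):L\ge2N_n-\sqrt{N_n}\}\longrightarrow0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{shift}, $\mathcal E_n\le\K(\sigma)$. It suffices to show that every subsequence has a further subsequence along which $\liminf\mathcal E_n\ge\K(\sigma)$.

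Let $\tilde\mu_n$ be the measure with the same mass as $\mu_n$, the same $a_k,b_k$ for $k\le N_n$, and $a_k=1$, $b_k=0$ for $k>N_n$. The two measures have the same moments up to order $2N_n+1$, and $\K(\tilde\mu_n)=\mathcal E_n+\int W_n\,d\nu$. Setting $a_{N_n+1}=0$ in the Jacobi matrix of $\tilde\mu_n$ leaves a direct sum with spectrum in $I$. The part removed has one positive and one negative eigenvalue. So $\supp\tilde\mu_n\setminus I$ has at most two points, and they stay in a bounded set.

Fix a compact interval $I'\subset\U$ containing $I$ in its interior. Let $\pi_n$ be the polynomial with leading coefficient $\pm1$, positive on $I'$, with simple zeros at the points of $\supp\tilde\mu_n\setminus I'$ and no others. Along a subsequence, $\pi_n\to\pi_*$ and $B_n\to B$ uniformly on $I'$, and $\pi_*>0$ on $I$. The measures $\tau_n=\pi_nw_n\tilde\mu_n$ belong to $\mathcal M(I')$. For $\deg T<2N_n$,
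\[
 \int\frac T{w_n}\,d\tau_n=\int T\pi_n\,d\mu_n=\int\frac T{w_n}\,\pi_ne^{-B_n}\,d\sigma .
\]
Apply Lemma \ref{lemapprox}, first to $f=1$ and then to an arbitrary polynomial. We find that the masses of $\tau_n$ are bounded and that $\tau_n\to\pi_*e^{-B}\sigma$ weakly. Removing mass points does not increase $\K$, so
\[
 \K(\tau_n)\le\K(\tilde\mu_n)-\int\ln(\pi_nw_n)\,d\nu=\mathcal E_n+\int(B_n-\ln\pi_n)\,d\nu .
\]
Lower semicontinuity and \eqref{shift} now give $\K(\sigma)\le\liminf\mathcal E_n$. This proves \eqref{varsum}.

The sequence remains admissible when $N_n$ is replaced by $N_n'=N_n-\lfloor\sqrt{N_n}\rfloor$. If $\K(\sigma)<\infty$, then \eqref{varsum} for this sequence says that $\sum_{r>2N_n'}\varepsilon_r(\mu_n)\to0$. Hence $\sup_{r>2N_n'}|u_r(\mu_n)|\to0$, and \eqref{tail} follows.
\end{proof}

\subsection{The Toda flow}
For $\mu\in\mathcal M(I)$ put
\[
 X_k=\frac{P_{k+1}}{P_k}=\frac1\zeta+\xi_k^-,\qquad Y_k=\frac{R_{k+1}}{R_k}=\zeta+\xi_k^+,\qquad G_k=\frac{P_kR_k}{\gamma_k},
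\]
so that $\delta_k=\|\xi_k^-\|_\Gamma+\|\xi_k^+\|_\Gamma$. The three-term relation and the identity $P_{k+1}R_k-R_{k+1}P_k=\gamma_k$ give $G_k=1/(X_k-Y_k)$ and, for $k\ge1$,
\begin{equation}\label{XY}
 X_k=z-b_k-\frac{a_k^2}{X_{k-1}},\qquad Y_k=z-b_k-\frac{a_k^2}{Y_{k-1}},\qquad a_k^2G_k=X_{k-1}Y_{k-1}G_{k-1}.
\end{equation}
The functions $G_k$, $1/X_k$ and $Y_k/a_{k+1}^2$ are diagonal resolvent entries of the Jacobi matrix or of one of its compressions. They are thus Cauchy transforms of probability measures on $I$. In particular, on $\Gamma$ their moduli lie between two positive constants independent of $\mu$ and $k$, and $\delta_k$ is bounded. For $f$ holomorphic in $\U$ and $i=0,1,2$, orthogonality gives
\begin{equation}\label{contour}
 \frac1{\gamma_k}\int fP_k^{2-i}P_{k+1}^i\,d\mu=\frac1{2\pi\mathrm i}\oint_\Gamma f\,\Theta_i\,dz,\qquad(\Theta_0,\Theta_1,\Theta_2)=(G_k,\;Y_kG_k,\;X_kY_kG_k).
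\end{equation}

Let $V$ be holomorphic and bounded in $\U$, and real on $\U\cap\RR$. The constants in this subsection depend only on $I,\U,\Gamma,\rho$ and a bound for $|V|$. Write $[f]=\frac1{2\pi\mathrm i}\oint_\Gamma Vf\,dz$ and define the \emph{fluxes}
\[
 \F_{2k}=[\xi_k^-\xi_k^+G_k],\qquad\F_{2k-1}=[(\xi_k^-+b_k)(\xi_k^++b_k)G_k],\qquad k\ge0 .
\]
The coefficients of $e^{-tV}\mu$ evolve by a flow of the Toda hierarchy. A dot denotes $d/dt$.

\begin{lemma}\label{lemflux}
Along $e^{-tV}\mu$ we have $\displaystyle\frac d{dt}\sum_{r=0}^L\varepsilon_r=\int V\,d\nu+\F_L$ for every $L\ge0$.
\end{lemma}

\begin{proof}
Differentiating the orthogonality relations gives
\begin{equation}\label{Pdot}
 \frac{\dot\gamma_k}{\gamma_k}=-[G_k],\qquad\dot P_k=\sum_{i<k}\frac{P_i}{\gamma_i}\int VP_kP_i\,e^{-tV}d\mu .
\end{equation}
The coefficient of $z^k$ in $P_{k+1}$ is $-(b_0+\dots+b_k)$. Hence $\dot b_k=[Y_{k-1}G_{k-1}]-[Y_kG_k]$, where the first term is absent for $k=0$. By \eqref{XY}, $Y_{k-1}G_{k-1}=(z-b_k-X_k)G_k$, and the right side vanishes for $k=0$. Thus $\dot b_k=-[(b_k+\xi_k^-+\xi_k^+)G_k]$, and so
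\[
 b_k\dot b_k=\F_{2k}-\F_{2k-1},\qquad k\ge0 .
\]
Now let $k\ge1$, and write $X,Y,G$ for $X_{k-1},Y_{k-1},G_{k-1}$. By \eqref{XY}, $\xi_k^-+b_k=\zeta-a_k^2/X$ and $\xi_k^++b_k=1/\zeta-a_k^2/Y$. Therefore
\[
 \F_{2k-1}=[(XY/a_k^2-\zeta X-Y/\zeta+a_k^2)G],\qquad\F_{2k-2}=[(XY-\zeta X-Y/\zeta+1)G].
\]
Subtracting, and using \eqref{XY} and \eqref{Pdot},
\[
 \F_{2k-1}-\F_{2k-2}=(a_k^2-1)[G_{k-1}-G_k]=(a_k^2-1)\frac d{dt}\ln a_k^2=\dot\varepsilon_{2k-1}.
\]
Finally, $\xi_0^-+b_0=\zeta$ and $\xi_0^++b_0=1/\zeta-1/G_0$. Since $\zeta=\widehat\nu$, we get $\F_{-1}=[G_0]-\int V\,d\nu$. Hence $\dot\varepsilon_0=b_0\dot b_0+[G_0]=\F_0+\int V\,d\nu$. The sum telescopes.
\end{proof}

Let
\[
 \widehat V_l=\Big[\frac{\zeta^l}{\zeta^{-1}-\zeta}\Big]=\frac1\pi\int_0^\pi V(2\cos\theta)\cos l\theta\,d\theta=O(\rho^{2l}),\qquad l\ge0 .
\]

\begin{lemma}\label{lemexp}
For all $\mu\in\mathcal M(I)$ and $k,L\ge0$,
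\[
 \delta_k\le CD_{2k},\qquad\F_L=-\sum_{-1\le r\le L<r'}\widehat V_{r'-r}\,u_ru_{r'}+O(D_L^3).
\]
\end{lemma}

\begin{proof}
Extend the Jacobi matrix of $\mu$ to an operator $J$ on $\ell^2(\ZZ)$ by $a_0=0$ and $a_k=1$, $b_k=0$ for $k<0$. Its spectrum lies in $I$. Let $J_0$ be the free two-sided matrix, whose resolvent has entries $\zeta^{|k-l|}/(\zeta^{-1}-\zeta)$. By the identity
\[
 (z-J)^{-1}-(z-J_0)^{-1}=(z-J_0)^{-1}(J-J_0)(z-J)^{-1},
\]
the entries in row $k$ of the two resolvents differ by $O(D_{2k})$ on $\Gamma$. The entries $(k,k)$ and $(k,k+1)$ of the first one are $G_k$ and $Y_kG_k/a_{k+1}$. Since $|G_k|$ is bounded below and $X_k=Y_k+1/G_k$, we obtain $\delta_k\le CD_{2k}$.

Expand $X_k=z-b_k-a_k^2/X_{k-1}$ and $Y_k=a_{k+1}^2/(z-b_{k+1}-Y_{k+1})$. The denominators are bounded away from zero on $\Gamma$, so
\[
 \xi_k^-=-u_{2k}-\zeta u_{2k-1}+\zeta^2\xi_{k-1}^-+O(D_{2k}^2),\qquad
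 \xi_k^+=\zeta u_{2k+1}+\zeta^2u_{2k+2}+\zeta^2\xi_{k+1}^++O(D_{2k}^2),
\]
with $\xi_{-1}^-:=0$. We iterate, using $D_{2k\pm2i}\le\rho^{-2i}D_{2k}$ and $\max_\Gamma|\zeta|<\rho^2$:
\[
 \xi_k^-=-\sum_{i=0}^{2k+1}\zeta^iu_{2k-i}+O(D_{2k}^2),\qquad\xi_k^+=\sum_{i\ge1}\zeta^iu_{2k+i}+O(D_{2k}^2).
\]
Adding $b_k$ to both expressions moves the term $i=0$ from the first sum to the second. Since $G_k=(\zeta^{-1}-\zeta)^{-1}+O(D_{2k})$, the formula for $\F_L$ follows for $L=2k$ and $L=2k-1$.
\end{proof}

In the next lemma $\varphi_k=P_k/\sqrt{\gamma_k}$, $g=-\ln|\zeta|$, and $\mathcal PV$ is the harmonic function in $\overline\CC\setminus[-2,2]$ with boundary values $V$.

\begin{lemma}\label{lemloc}
For $\mu\in\mathcal M(I)$, $N\ge0$ and $0\le t\le1$,
\begin{equation}\label{gron}
 C^{-1}\delta_N(\mu)\le\delta_N(e^{-tV}\mu)\le C\delta_N(\mu),\qquad|u_{2N+1}|+|u_{2N+2}|+\delta_{N+1}\le C\delta_N .
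\end{equation}
If $\delta_N(\mu)$ is small enough, then for $i=0,1$, uniformly on and outside $\Gamma$,
\begin{equation}\label{incr}
 \ln\Big|\frac{\varphi_{N+i}(z;e^{-V}\mu)}{\varphi_N(z;\mu)}\Big|=i\,g(z)+\tfrac12\mathcal PV(z)+O(\delta_N(\mu)).
\end{equation}
\end{lemma}

\begin{proof}
Let $S_0(z),S_1(z),S_2(z)$ be the three integrals \eqref{contour} for the measure $e^{-tV}\mu$, with $k=N$ and $f(x)=f_z(x)=(V(z)-V(x))/(z-x)$. Let $K(z,x)=\sum_{k\le N}P_k(z)P_k(x)/\gamma_k$, and let $\tilde K$ be the same sum with $R_k(z)$ in place of $P_k(z)$. The Christoffel--Darboux formulas read
\begin{align*}
 \gamma_N(z-x)K&=P_{N+1}(z)P_N(x)-P_N(z)P_{N+1}(x),\\
 \gamma_N\big((z-x)\tilde K-1\big)&=R_{N+1}(z)P_N(x)-R_N(z)P_{N+1}(x).
\end{align*}
Insert $V(x)=V(z)-(z-x)f_z(x)$ in \eqref{Pdot} and use the first formula. This gives
\[
 \dot P_N=(V-[G_N]+S_1)P_N-S_0P_{N+1},\qquad\dot P_{N+1}=S_2P_N-S_1P_{N+1}.
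\]
We have $\dot R_k=\int(\dot P_k-VP_k)(z-x)^{-1}e^{-tV}d\mu$. By the second formula, $e^{tV}R_N$ and $e^{tV}R_{N+1}$ satisfy the same linear system. Hence both $X_N$ and $Y_N$ solve the Riccati equation
\begin{equation}\label{ric}
 \dot X=S_0X^2-(2S_1+V-[G_N])X+S_2 .
\end{equation}

Let $\varpi$ be the arcsine probability measure on $[-2,2]$. The kernel $f_z(x)$ is bounded on $\Gamma\times\Gamma$. By \eqref{contour}, up to errors $O(\delta_N)$ on $\Gamma$,
\[
 S_0=S_2=\int f_z\,d\varpi,\qquad S_1=\frac12\int xf_z\,d\varpi,\qquad[G_N]=\int V\,d\varpi .
\]
With these values the right side of \eqref{ric} vanishes at $X=\zeta^{\pm1}$, because then $X^2-xX+1=(z-x)X$. Thus $|\dot\xi_N^\pm|\le C\delta_N$ on $\Gamma$, and Gronwall's inequality gives the first part of \eqref{gron}. The same substitution gives, on $\Gamma$,
\[
 \frac{\dot\varphi_N}{\varphi_N}=V-\tfrac12[G_N]+S_1-S_0X_N=\frac{\sqrt{z^2-4}}2\int\frac{V(x)}{z-x}\,d\varpi(x)+O(\delta_N).
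\]
The real part of the main term is $\frac12\mathcal PV$. Integration in $t$ and the maximum principle yield \eqref{incr} for $i=0$.

At infinity, $\xi_N^+=u_{2N+1}z^{-1}+(1+u_{2N+1})u_{2N+2}z^{-2}+\cdots$. Hence $|u_{2N+1}|+|u_{2N+2}|\le C\delta_N$. The bound for $\delta_{N+1}$ follows from \eqref{XY} when $\delta_N$ is small, and it is trivial otherwise. Finally, $\varphi_{N+1}/\varphi_N=X_N/a_{N+1}$, which gives \eqref{incr} for $i=1$.
\end{proof}

\subsection{Auxiliary estimates for Nikishin systems}\label{ssvec}
Assume in this subsection that $\Delta_j\subset I_j$ for all $j$. Scalar notation and results are applied to $\mu_{\n,j}$, $\U_j$, $\Gamma_j$ after the increasing affine change of variable that maps $\Delta_j$ onto $[-2,2]$. Put
\[
 \delta(\n)=\sum_{j=1}^m\delta_{\eta_{\n,j}}(\mu_{\n,j}).
\]
By \eqref{varying}, $h_{\n,j-1}$ is a fixed multiple of the function $G_{\eta_{\n,j}}$ of $\mu_{\n,j}$. Hence, on and outside $\Gamma_j$,
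\begin{equation}\label{hlim}
 h_{\n,j-1}=\widehat{\varpi}_j\,\big(1+O(\delta(\n))\big),
\end{equation}
where $\varpi_j$ is the arcsine probability measure of $\Delta_j$.

We have $\mu_{\n+\vv,j}=e^{-V}\mu_{\n,j}$, where on $I_j$
\begin{equation}\label{Vj}
 V=\ln\Big|\frac{Q_{\n+\vv,j-1}}{Q_{\n,j-1}}\Big|+\ln\Big|\frac{Q_{\n+\vv,j+1}}{Q_{\n,j+1}}\Big|+\ln\Big|\frac{h_{\n,j}}{h_{\n+\vv,j}}\Big| .
\end{equation}
Both $V$ and $\ln|h_{\n,j}|$ extend holomorphically from $I_j$ to a convex neighborhood of $\overline\U_j$. For fixed $\vv$, the real parts of the extensions are bounded uniformly in $\n$ by Lemma \ref{lembound}. The extensions are therefore uniformly bounded in $\U_j$.

\begin{lemma}\label{lemratio}
Fix $\vv\in\ZZ_+^m$. Then $\delta(\n+\vv)\le C\delta(\n)$. If $\delta(\n)$ is small enough, then for $j=1,\dots,m$
\[
 \ln\Big|\frac{Q_{\n+\vv,j}}{Q_{\n,j}F_j^\vv}\Big|=O(\delta(\n))\quad\text{on and outside }\Gamma_j,\qquad
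 \ln\frac{\kappa_{\n+\vv,j}}{\kappa_{\n,j}}=k_j^\vv+O(\delta(\n)).
\]
\end{lemma}

\begin{proof}
It suffices to treat $\vv=\e_l$. The first claim follows from \eqref{gron}. Apply \eqref{incr} with $V$ from \eqref{Vj} and $i=\eta_{\vv,j}$. By \eqref{hlim}, the last term of \eqref{Vj} is $O(\delta(\n))$ on $\Delta_j$. Subtracting \eqref{Feq}, we see that
\[
 f_j=\ln\big|Q_{\n+\vv,j}/(Q_{\n,j}F_j^\vv)\big|,\qquad k_j=\ln(\kappa_{\n+\vv,j}/\kappa_{\n,j})-k_j^\vv
\]
satisfy the hypotheses of Lemma \ref{lemlin}, with $E_j$ the closed exterior of $\Gamma_j$ and $\delta=C\delta(\n)$.
\end{proof}

The next lemma goes in the opposite direction. Write $\B_{\n,j}=\A_{\n+\e_1,j}/\A_{\n,j}$ and $\psi=\psi^{\e_1}=\chi-\mathsf b_1$.

\begin{lemma}\label{lemfact}
Let $A_j\subset\U_j\setminus I_j$ be a closed annular neighborhood of $\Gamma_j$. Then
\[
 \delta(\n)\le C\sum_{j=1}^m\big(\|\B_{\n,j}-\psi_j\|_{A_j}+\|\B_{\n,j-1}-\psi_{j-1}\|_{A_j}\big).
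\]
\end{lemma}

\begin{proof}
Fix $j$ and normalize $\Delta_j=[-2,2]$. Let $\mu=\mu_{\n,j}$ and $N=\eta_{\n,j}$, and let $\epsilon$ be the $j$-th term on the right. We prove $\delta_N(\mu)\le C\epsilon$, and we may assume that $\epsilon$ is small.

By \eqref{forms} there is a constant $c\ne0$ with $\A_{\n,j}\,d\sigma_j=c\,Q_{\n,j-1}P_N\,d\mu$ and $\A_{\n,j-1}=c\,Q_{\n,j-1}R_N$. The function $T=\B_{\n,j}P_N$ is holomorphic in $\U_j$, and
\[
 \tilde T(z):=\B_{\n,j-1}(z)R_N(z)=\frac1{Q_{\n,j-1}(z)}\int\frac{Q_{\n,j-1}(x)T(x)}{z-x}\,d\mu(x).
\]
Thus $\tilde T-T\widehat\mu$ is holomorphic in $\U_j$, and so is $R_k-P_k\widehat\mu$ for every $k$. It follows that
\[
 \alpha=(TR_N-\tilde TP_N)/\gamma_N,\qquad\beta=(\tilde TP_{N+1}-TR_{N+1})/\gamma_N
\]
are holomorphic in $\U_j$. They satisfy
\[
 \B_{\n,j}=\alpha X_N+\beta,\qquad\B_{\n,j-1}=\alpha Y_N+\beta .
\]
Define $\alpha^*,\beta^*$ by $\psi_j=\alpha^*/\zeta+\beta^*$ and $\psi_{j-1}=\alpha^*\zeta+\beta^*$. Crossing $\Delta_j$ interchanges $\psi_j$ with $\psi_{j-1}$ and $\zeta$ with $1/\zeta$, and $\zeta$ is a local coordinate at the two branch points. Hence $\alpha^*$ and $\beta^*$ are holomorphic in $\U_j$. Moreover, $\alpha^*$ has no zeros there, because $\psi$ is a conformal bijection of $\mathcal R$ onto $\overline\CC$. On $A_j$,
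\[
 \frac\alpha{\alpha^*}\cdot\frac{X_N-Y_N}{\zeta^{-1}-\zeta}=\frac{\B_{\n,j}-\B_{\n,j-1}}{\psi_j-\psi_{j-1}}=1+O(\epsilon).
\]
The second factor on the left is holomorphic and zero free in $\overline\CC\setminus I_j$, and it equals $1$ at infinity. By the argument principle, the first factor has no zeros on $A_j$ or inside it. Take logarithms and separate the two terms by Cauchy integrals over the boundary curves of $A_j$. This shows that each factor is $1+O(\epsilon)$ on a smaller annular neighborhood of $\Gamma_j$. There
\[
 \xi_N^++\Big(\frac\beta\alpha-\frac{\beta^*}{\alpha^*}\Big)=\frac{\B_{\n,j-1}}\alpha-\frac{\psi_{j-1}}{\alpha^*}=O(\epsilon).
\]
The function $\xi_N^+$ is holomorphic outside $I_j$ and vanishes at infinity, while the bracket is holomorphic on and inside the annulus. A second Cauchy integral gives $\xi_N^+=O(\epsilon)$ on $\Gamma_j$. The estimate of the second factor gives $\xi_N^--\xi_N^+=O(\epsilon)$, which completes the proof.
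\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem \ref{thvar}}
For $n\le t\le n+1$ put $W_t=W_n+(t-n)V_n$ and $\mu_t=e^{-W_t}\sigma$. All quantities below refer to $\mu_t$ and to $V=V_n$. Set
\[
 E_L(t)=\sum_{r=0}^L\varepsilon_r(\mu_t)-\int W_t\,d\nu .
\]
By Lemma \ref{lemflux} and \eqref{shift},
\[
 \dot E_L=\F_L\quad(t\notin\ZZ),\qquad E_0\le E_L\le\K(\sigma).
\]
The fluxes are bounded, so $E_0(t)=O(1+t)$.

Suppose first that $\sum\delta_{N_n}(\mu_n)^2<\infty$. With $\mathcal E_n=E_{2N_n}(n)$,
\[
 \mathcal E_{n+1}-\mathcal E_n=\int_n^{n+1}\F_{2N_n}\,dt+\sum_{r=2N_n+1}^{2N_n+2p}\varepsilon_r(\mu_{n+1}).
\]
By the definition of $\F_{2N}$ and \eqref{gron}, this is $O(\delta_{N_n}(\mu_n)^2)$ for large $n$. Hence $\mathcal E_n$ is bounded, and $\K(\sigma)<\infty$ by Lemma \ref{lemsum}.

Suppose now that $\K(\sigma)<\infty$. Let $V^*=\lim V_n$; the convergence is uniform on $[-2,2]$ by Vitali's theorem. Then $W_n/n\to V^*$. Let $\tau$ be a weak limit point of the zero counting measures of $w_n$ divided by $n$. It is a positive measure on $Z$ of mass $|\tau|\le2p$, and $V^*(x)=\text{const}+\int\ln|x-y|\,d\tau(y)$. Therefore $l\,\widehat{V^*_l}=-\int\zeta(y)^l\,d\tau(y)$ for $l\ge1$, and
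\begin{equation}\label{speed}
 p-\sum_{l\ge1}l\,\widehat{V^*_l}\cos l\theta=p-\frac{|\tau|}2+\frac12\int\frac{1-\zeta(y)^2}{|e^{\mathrm i\theta}-\zeta(y)|^2}\,d\tau(y)>0
\end{equation}
for all $\theta$. The Fourier coefficients of $V=V_n$ are $O(\rho^{2l})$ uniformly in $n$. So we can fix $\alpha>0$ with $\rho e^\alpha<1$, and $c>0$, such that for all large $n$ and all $\theta$
\begin{equation}\label{symbol}
 p\alpha-\sum_{l\ge1}\sinh(\alpha l)\,\widehat V_l\cos l\theta\ge2c .
\end{equation}

Put
\[
 \phi_r=\tanh\alpha(r-2pt),\qquad s_r=\frac1{\cosh\alpha(r-2pt)},\qquad\Sigma(t)=\sum_{r\ge-1}s_r^2u_r^2 .
\]
These weights satisfy
\begin{equation}\label{weights}
 \phi_{r'}-\phi_r=\sinh(\alpha(r'-r))\,s_rs_{r'},\qquad\dot\phi_r=-2p\alpha s_r^2,\qquad s_{r'}\le e^{\alpha|r'-r|}s_r .
\end{equation}
Consider
\[
 \mathcal I(t)=\sum_{L\ge0}(\phi_{L+1}-\phi_L)E_L(t)\le2|\K(\sigma)| .
\]
The $E_L$ and $\F_L$ are bounded uniformly in $L$ on bounded time intervals, and the weights decay exponentially. So $\mathcal I$ is continuous, and it may be differentiated term by term for $t\notin\ZZ$. Summation by parts gives
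\[
 \dot{\mathcal I}=2p\alpha s_0^2E_0+2p\alpha\sum_{r\ge1}s_r^2\varepsilon_r+\sum_{L\ge0}(\phi_{L+1}-\phi_L)\F_L .
\]
In the second term we use $2\varepsilon_r\ge u_r^2-|u_r|^3\ge u_r^2-D_r^3$. In the third we use Lemma \ref{lemexp}, sum over $r\le L<r'$, and apply \eqref{weights}. The first term, and the terms with $r\le0$ or $L=-1$ that are needed to complete the sums, are $O(e^{-\alpha t})$. We obtain
\begin{equation}\label{virial}
 \dot{\mathcal I}\ge p\alpha\,\Sigma-\sum_{-1\le r<r'}\sinh(\alpha(r'-r))\,\widehat V_{r'-r}\,(s_ru_r)(s_{r'}u_{r'})-C\sum_{L\ge0}s_L^2D_L^3-Ce^{-\alpha t}.
\end{equation}
The first two terms are a Toeplitz quadratic form in $(s_ru_r)$ whose symbol is the left side of \eqref{symbol}. Together they are at least $2c\,\Sigma$.

For the cubic term, \eqref{weights} and Young's inequality give $\sum_Ls_L^2D_L^2\le C\Sigma$. The pairs $(W_t,\lfloor pt\rfloor)$ are admissible along every sequence $t\to\infty$. By \eqref{tail}, $D_L\to0$ uniformly for $L\ge2pt-\frac12\sqrt t$. For the remaining $L$, the $D_L$ are bounded and the weights $s_L^2$ have sum $O(e^{-\alpha\sqrt t})$. So for large $t$, \eqref{virial} becomes
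\[
 \dot{\mathcal I}\ge c\,\Sigma(t)-Ce^{-\alpha\sqrt t}.
\]
Since $\mathcal I$ is bounded above, $\int^\infty\Sigma(t)\,dt<\infty$. Finally, for $n\le t\le n+1$, \eqref{gron}, Lemma \ref{lemexp} and the Cauchy--Schwarz inequality give
\[
 \delta_{N_n}(\mu_n)^2\le C\delta_{N_n}(\mu_t)^2\le CD_{2N_n}(\mu_t)^2\le C\Sigma(t).
\]
Integrating over $[n,n+1]$ and summing over $n$ completes the proof.\hfill$\Box$

\subsection{Proof of Theorem \ref{main}}
We first apply Theorem \ref{thvar} to the Nikishin system.

\begin{lemma}\label{lemkey}
Let $\Delta_j\subset I_j$ for all $j$, let $\p$ satisfy \eqref{ray}, and fix $\vv\in\ZZ_+^m$. Then condition (a) of Theorem \ref{main} holds if and only if $\sum_n\delta(n\p+\vv)^2<\infty$.
\end{lemma}

\begin{proof}
Let $\n=n\p+\vv$. For each $j$ write $\mu_{\n,j}=e^{-W_n}\sigma_j$, with
\[
 w_n=\pm Q_{\n,j-1}Q_{\n,j+1},\qquad B_n=-\ln(\pm h_{\n,j}),\qquad N_n=n\eta_j+\eta_{\vv,j}.
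\]
By \eqref{ray} and the remark following \eqref{Vj}, this sequence is admissible and the $V_n$ are uniformly bounded. Either of the two conditions implies $\delta(\n)\to0$. For the second this is obvious, and for (a) it follows from \eqref{tail} and Lemma \ref{lemexp}. By Lemma \ref{lemratio}, \eqref{hlim} and \eqref{Vj}, the $V_n$ then converge on $\Delta_j$. Hence Theorem \ref{thvar} applies to each $\sigma_j$.
\end{proof}

\emph{Condition (a) implies (b) and (c).} Condition (a) forces $\Delta_j\subset I_j$. By Lemmas \ref{lemkey} and \ref{lemratio}, for every fixed $\vv$ and large $n$,
\begin{equation}\label{l2ratio}
 \frac{Q_{n\p+\vv}}{Q_{n\p}}=\psi_m^\vv+O(\delta(n\p)),\qquad\sum_n\delta(n\p)^2<\infty ,
\end{equation}
uniformly on a large circle. Divide \eqref{NN} at $\n=n\p+\vv$ by $Q_\n$. Up to errors $O(\delta(n\p))$, the function $z-Q_{\n+\e_l}/Q_\n$ equals $z-\chi_m+\mathsf b_l$, and the functions multiplying $\mathsf b_{\n,l}$ and $\mathsf a_{\n,i}$ equal $1$ and $1/(\chi_m-\mathsf b_i)$. These last $m+1$ functions are linearly independent. Evaluating at $m+1$ suitable points and comparing with \eqref{unif}, we get $\mathsf a_{\n,i}=\mathsf a_i+O(\delta(n\p))$ and $\mathsf b_{\n,l}=\mathsf b_l+O(\delta(n\p))$. This is (c). The same argument applied to \eqref{step}, with direction $\vec1$ and $k$ in a fixed residue class modulo $m$, gives (b).

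By Subsection \ref{sslimit}, both remaining implications are contained in the next lemma.

\begin{lemma}\label{lemconv}
If there is a square summable transfer system along some $\p$ satisfying \eqref{ray}, then condition (a) holds.
\end{lemma}

\begin{proof}
Let $\Omega_j=\CC\setminus(I_j\cup I_{j+1})$.

\emph{Step 1: pointwise limits.} We use Poincar\'e's theorem for systems \cite{MN}. It states that if $M_n\to M$, the eigenvalues of $M$ have distinct moduli, and $\mathbf x_{n+1}=M_n\mathbf x_n$ with all $\mathbf x_n\ne0$, then the direction of $\mathbf x_n$ converges to an eigendirection of $M$.

Let $z\notin\RR$. By \eqref{transfer} and Lemma \ref{lemorder}, the eigenvalues of $M(z)$ are the $\Lambda_i(z)$, and $|\Lambda_0(z)|<\dots<|\Lambda_m(z)|$. All components of $\vec\A_{n,j}(z)$ and of the eigenvectors $\mathbf v_i(z)$ are non-zero. So there is an index $i(j)$ such that the direction of $\vec\A_{n,j}(z)$ tends to that of $\mathbf v_{i(j)}(z)$. Then $|\A_{n\p+\vv_0,j}(z)|^{1/n}\to|\Lambda_{i(j)}(z)|$. Lemma \ref{lemdecay} gives $i(0)<i(1)<\dots<i(m)$, so $i(j)=j$.

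By \eqref{forms} and Lemma \ref{lembound}, a quotient of two components of $\vec\A_{n,j}$ is a constant times a function that is locally bounded above and away from zero in $\Omega_j$, uniformly in $n$. The constants are bounded, by the convergence at a non-real point. By Vitali's theorem these quotients converge locally uniformly in $\Omega_j$. In particular, for a suitable $\vv$, the functions $\B_{n\p+\vv,j}$ converge locally uniformly in $\Omega_j$ to a holomorphic function that equals $\psi_j$ off the real line.

\emph{Step 2: $\Delta_j\subset I_j$.} Since $\psi$ is injective on $\mathcal R$, the function $\psi_j$ has a jump at every interior point of $\Delta_j\cup\Delta_{j+1}$. By Step 1, each of these two intervals lies in $I_j$ or in $I_{j+1}$. The winding number of $\B_{\n,j}$ along $\Gamma_j$ is $1$, so the same holds for $\psi_j=\text{const}\cdot F_j^{\e_1}/F_{j+1}^{\e_1}$. For $i=j,j+1$ with $i\le m$, the winding number of $F_i^{\e_1}$ along $\Gamma_j$ is $1$ if $\Delta_i\subset I_j$, and $0$ otherwise. Hence $\Delta_j\subset I_j$.

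\emph{Step 3: square summability.} Fix $j$ and a compact set $E\subset\Omega_j$, and put $\epsilon_n=\|M_n-M\|_E$. By continuity, the eigenvalues of $M(z)$ are the $\Lambda_i(z)$ for real $z$ as well, taking boundary values from above. By Lemma \ref{lemorder} and Step 2, for $z\in E$ the eigenvalue $\Lambda_j(z)$ is simple and no other eigenvalue has the same modulus. Let $\mathbf l$ be the corresponding left eigenvector, with $\mathbf l\,\mathbf v_j=1$. By Step 1, for large $n$,
\begin{equation}\label{decomp}
 \vec\A_{n,j}=c_n(\mathbf v_j+\mathbf y_n),\qquad\mathbf l\,\mathbf y_n=0,\qquad\|\mathbf y_n\|_E\to0,
\end{equation}
with scalar functions $c_n$ that do not vanish on $E$. Substitution in \eqref{transfer} gives
\begin{equation}\label{cy}
 \frac{c_{n+1}}{c_n}=\Lambda_j+\mathbf l\,(M_n-M)(\mathbf v_j+\mathbf y_n),\qquad\mathbf y_{n+1}=\Lambda_j^{-1}M\mathbf y_n+O(\epsilon_n).
\end{equation}
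On the kernel of $\mathbf l$, the matrix $\Lambda_j^{-1}M$ has no eigenvalue of modulus one. Its Riesz projections split this kernel into a contracting and an expanding part, uniformly on $E$. We solve the second relation in \eqref{cy} forward on the first part. On the second part we solve it backward, using that $\mathbf y_n$ is bounded. For some $\rho_1<1$ this gives
\[
 \|\mathbf y_n\|_E\le C\rho_1^n+C\sum_k\rho_1^{|n-k|}\epsilon_k .
\]
Hence $\sum_n\|\mathbf y_n\|_E^2<\infty$, and so $\sum_n\|\B_{n\p+\vv,j}-\psi_j\|_E^2<\infty$.

The annulus $A_j$ lies in $\Omega_j\cap\Omega_{j-1}$. Lemma \ref{lemfact} therefore gives $\sum_n\delta(n\p+\vv)^2<\infty$, and Lemma \ref{lemkey} gives (a).
\end{proof}

This completes the proof of Theorem \ref{main}.\hfill$\Box$

\subsection{Necessary and sufficient conditions for strong asymptotics}

\begin{proof}[Proof of Theorem \ref{thSA}]
We first show that \eqref{SA} implies condition (a). Fix $j$ and pass to the variable in which $\Delta_j=[-2,2]$. Write $\mu_{n\p,j}=e^{-W_n}\sigma_j$ and $N=n\eta_j$; this sequence is admissible, as in Lemma \ref{lemkey}. Let $\lambda$ be the image of $\lambda_j$. By \eqref{SA}, \eqref{equil} and Lemma \ref{lembound}, there is a constant $\omega$ such that
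\begin{equation}\label{crude}
 \ln|\varphi_N|=N(\omega-U^\lambda)+O(1)\ \text{ near }\infty,\qquad W_n=2N(\omega-U^\lambda)+O(1)\ \text{ on }[-2,2].
\end{equation}
Compare expansions at infinity in the first relation. We get $-\ln\gamma_N=2N\omega+O(1)$, and the zeros $x_i$ of $P_N$ satisfy $\sum x_i^2=N\int x^2d\lambda+O(1)$. Since $\sum x_i^2=\sum_{k<N}(b_k^2+2a_k^2)$,
\[
 \mathcal E_n=\frac12\sum_ix_i^2-N-\ln\gamma_N-\int W_n\,d\nu+O(1)=N\int\Big(\frac{x^2}2-1+2U^\nu(x)\Big)d\lambda(x)+O(1).
\]
The integrand vanishes, because $U^\nu(x)=\frac12-\frac{x^2}4$ on $[-2,2]$. So $\mathcal E_n$ is bounded, and $\sigma_j\in\KS(\Delta_j)$ by Lemma \ref{lemsum}.

Now assume (a). We must show that \eqref{SA} is equivalent to the convergence of \eqref{series}. The transfer system is square summable by Theorem \ref{main}, so \eqref{decomp} and \eqref{cy} hold. Let $\mathcal D_n(y,z)$ and $\mathcal D(y,z)$ be the two determinants in \eqref{series}. The adjugate of $\Lambda_j-M$ is $\partial_y\mathcal D(\Lambda_j,z)\,\mathbf v_j\mathbf l$. Hence $\mathcal D_n(\Lambda_j,z)=-\partial_y\mathcal D(\Lambda_j,z)\,\mathbf l(M_n-M)\mathbf v_j+O(\epsilon_n^2)$, and on $E$
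\[
 \ln\frac{c_{n+1}}{\Lambda_jc_n}=-\frac{\mathcal D_n(\Lambda_j,z)}{\Lambda_j\,\partial_y\mathcal D(\Lambda_j,z)}+O(\epsilon_n^2+\|\mathbf y_n\|_E^2).
\]
The error is summable. The polynomials $\mathcal D_n-\mathcal D$ have degree at most $m$ in $y$ and bounded degree in $z$. For $z\notin\RR$, the $m+1$ roots $\Lambda_j(z)$ of $\mathcal D$ are distinct. By interpolation, \eqref{series} converges if and only if, for $j=0,\dots,m$ and $\n=n\p+\vv_0$, the functions $\A_{\n,j}/\Lambda_j^n$ converge locally uniformly in $\Omega_j$ to zero free limits.

By \eqref{forms} and \eqref{Lambda},
\begin{equation}\label{quot}
 \frac{\A_{\n,j}}{\Lambda_j^n}=\pm h_{\n,j}\,\frac{Q_{\n,j}/\Phi_j^{n\eta_j}}{Q_{\n,j+1}/\Phi_{j+1}^{n\eta_{j+1}}}\,\prod_{i>j}\Big(\frac{C_i^{n\eta_i}}{\kappa_{\n,i}}\Big)^2 .
\end{equation}
The curves $\Gamma_j$ may be taken as close to $I_j$ as we wish. So by \eqref{hlim} the $h_{\n,j}$ converge to zero free limits. By Lemma \ref{lemratio}, so do $Q_{\n,j}/Q_{n\p,j}$ and $\kappa_{\n,j}/\kappa_{n\p,j}$.

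If \eqref{SA} holds, then \eqref{quot} converges up to sign. The sign is eventually constant, because $c_{n+1}/(\Lambda_jc_n)\to1$. Hence \eqref{series} converges.

Conversely, suppose that \eqref{quot} has a zero free limit for every $j$. We argue by descending induction on $j\ge1$. Once the first limit in \eqref{SA} is known for $j+1$, \eqref{quot} shows that
\[
 \ln|Q_{n\p,j}/\Phi_j^{n\eta_j}|+2\sum_{i>j}\ln(C_i^{n\eta_i}/\kappa_{n\p,i})
\]
converges uniformly on $\Gamma_j$. By the maximum principle it converges uniformly outside $\Gamma_j$. The first term vanishes at infinity, so the two terms converge separately. This yields all the limits in \eqref{SA} except that of $\kappa_{n\p,1}$, which follows from \eqref{quot} with $j=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corSz}]
By \cite[Theorem 1.4]{GL}, (a) implies (b). Assume (b), fix $j$, and keep the notation of \eqref{crude}. Since $U^\varpi=0$ on $[-2,2]$, we get from \eqref{crude}
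\begin{equation}\label{lower}
 \ln\gamma_N+\int\ln w_n\,d\varpi=O(1).
\end{equation}
Let $f$ be a polynomial that is positive on $[-2,2]$. By Lemma \ref{lemapprox} there are real polynomials $T_n$ with $\deg T_n<2N$ and $T_n/w_n\to f$ uniformly on $[-2,2]$. For large $n$, the Fej\'er--Riesz theorem gives $T_n(2\cos\theta)=|\Xi(e^{\mathrm i\theta})|^2$. Here $\Xi$ is a real polynomial of degree less than $2N$ with $\Xi(0)^2=\exp\int\ln T_n\,d\varpi$. The function $\big(\zeta^{-N}\Xi(\zeta)+\zeta^N\Xi(1/\zeta)\big)/\Xi(0)$ is a monic polynomial in $z$ of degree $N$. The extremal property of $P_N$ gives
\[
 \gamma_N\le4\exp\Big(-\int\ln T_n\,d\varpi\Big)\int T_ne^{-W_n}\,d\sigma_j .
\]
Let $n\to\infty$ and use \eqref{lower}. We find $\int f\,d\sigma_j\ge c\exp\int\ln f\,d\varpi$, with $c>0$ independent of $f$. By Szeg\H{o}'s extremal theorem \cite[Chap.~2]{Simon}, the infimum over $f$ of $\int f\,d\sigma_j/\exp\int\ln f\,d\varpi$ equals $\exp\int\ln(\sigma_j'/\varpi')\,d\varpi$. This proves (a).

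Thus (a) is equivalent to (b) for every $\p$ satisfying \eqref{ray}. For $\p=\vec1$, (b) is equivalent to (c) by Theorem \ref{thSA}.
\end{proof}

\subsection{Cauchy biorthogonal polynomials}
The polynomials $Q_n:=Q_{n\e_1}$ form one of the two sequences of Cauchy biorthogonal polynomials of $(\sigma_1,\dots,\sigma_m)$. The other is obtained by reversing the order of the measures; see \cite[Lemma 2.4]{FLM} and \cite[\S3.4]{GL}. Theorem \ref{thSA} and Corollary \ref{corSz} apply to them with $\p=\e_1$. We can also state Theorem \ref{main} in terms of their own recurrence relation.

For $n\ge m$ let $\vec k=(n-m+1,1,\dots,1)$. Then $Q_{\vec k}\in\mathcal V((n-m+1)\e_1,n)$ and $zQ_{\vec k}\in\mathcal V((n-m)\e_1,n+1)$. The dimension count of Subsection \ref{ssrel} gives
\begin{equation}\label{cauchy}
 Q_{\vec k}=Q_n+\sum_{i=1}^{m-1}d_{n,i}Q_{n-i},\qquad zQ_{\vec k}=Q_{n+1}+\sum_{i=0}^m\tilde d_{n,i}Q_{n-i}.
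\end{equation}
Eliminating $Q_{\vec k}$ yields a recurrence relation of order $m+1$, valid also for the forms. For $m=2$ it is a four-term relation of the kind found in \cite{BGS}. With $\psi=\chi-\mathsf b_1$, define constants $d_i$ and $\tilde d_i$ by the polynomial identities
\[
 \prod_{l=2}^m(\chi-\mathsf b_l)=\psi^{m-1}+\sum_{i=1}^{m-1}d_i\psi^{m-1-i},\qquad z\prod_{l=1}^m(\chi-\mathsf b_l)=\psi^{m+1}+\sum_{i=0}^m\tilde d_i\psi^{m-i}.
\]

\begin{corollary}
The $2m$ sequences $d_{n,i}-d_i$ and $\tilde d_{n,i}-\tilde d_i$ are square summable if and only if $\sigma_j\in\KS(\Delta_j)$ for $j=1,\dots,m$.
\end{corollary}

\begin{proof}
The recurrence relation defines a transfer system along $\e_1$ with $\vv_i=i\e_1$. If the sequences are square summable, so is this system, and Lemma \ref{lemconv} applies. For the converse, divide \eqref{cauchy} by $Q_{n-m}$ and use \eqref{l2ratio} together with the linear independence of the powers of $\psi_m$.
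\end{proof}

\end{document}
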